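\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\OB}{\mathcal O}
\newcommand{\M}{\mathcal M}

\title{Rational curves in folded symplectic four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every closed oriented smooth 4-manifold has a folded symplectic structure whose fold is a \emph{planar} contact manifold and whose two sides are Stein fillings of it. Thus every such manifold is encoded by two positive factorizations of a single framed pure braid, and is swept out by a 2-sphere of punctured pseudo-holomorphic curves of genus zero. Earlier decompositions into Stein domains gave no bound on the genus.

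The proof rests on a stabilization theorem for open books in which every page is required to be planar. For homology spheres we show that there is exactly one obstruction, an integer, to relating two planar open books in this way.
\end{abstract}

\tableofcontents

\section{Introduction}

Pseudo-holomorphic curves say the most about a symplectic 4-manifold when they have genus zero. Families of embedded rational curves are regular, persist under deformation and fill out the manifold, which is the basis of Gromov's recognition theorems \cite{Gr}. Very few closed 4-manifolds have a symplectic form with such a family.

Folded symplectic forms \cite{CGW}, on the other hand, exist on all oriented 4-manifolds \cite{Ca}. Von Bergmann \cite{vB} proposed to use them to bring holomorphic curves to this whole class. He built a Fredholm theory for folds that carry a free circle action. On $S^4$ he found a compact family of rational curves whose reduced moduli space is a 2-sphere.

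We show that every closed oriented 4-manifold has a folded symplectic structure with a 2-sphere of rational curves. The main result is topological.

\begin{theorem}\label{thm:main}
Let $X$ be a closed connected oriented smooth 4-manifold. There are a compact planar surface $P$ and two positive allowable Lefschetz fibrations $X_\pm\to D^2$ with fiber $P$, inducing the same open book on their boundary $Z$, such that
\[
X\cong X_+\cup_Z\overline{X_-}.
\]
\end{theorem}

\begin{corollary}\label{cor:curves}
$X$ has a folded symplectic form with connected stable fold $Z$, such that $Z$ is a planar contact manifold and both sides are Stein fillings of it. Give the two sides suitable cylindrical ends. For generic compatible almost complex structures there is then a compactified moduli space of punctured genus zero curves which is homeomorphic to $S^2$. Exactly one of its curves passes through each point of $X$ outside a finite set of closed characteristics.
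\end{corollary}

Section \ref{sec:moduli} gives the precise statement. We let the almost complex structure degenerate along the fold, which in \cite{vB} is viewed as a limiting case of the theory. We make no claim about the tunneling maps defined there, and we do not extract numerical invariants.

Akbulut and Matveyev \cite{AM} split every closed oriented 4-manifold into two Stein domains. Etnyre and Fuller \cite{EF} split it into two achiral Lefschetz fibrations with matching open books. Baykur \cite{Ba} achieved both at once, and his theorem is the closest to ours: it is Theorem \ref{thm:main} without the word ``planar''. See \cite{GK} and \cite[\S5.4]{MRW} for related results and questions. In \cite{EF,Ba} the open books are matched by Giroux's stabilization theorem, which gives no control of the genus. For holomorphic curves the genus is decisive, since a page of genus $g$ has index $2-2g$. The same loss of index is the reason for the harmonic perturbation terms in \cite{ACH}.

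Planarity is a strong restriction. Fillings of planar contact manifolds are negative definite \cite{Et}, and they are all Lefschetz fibrations over any given planar open book \cite{We2}. Theorem \ref{thm:main} says that pairs of such fillings nevertheless produce all smooth structures on all closed oriented 4-manifolds.

To prove it we need a planar substitute for Giroux's theorem. The obvious statement is false. A planar open book is surgery on the closure of a framed pure braid. Let $Q$ be the linking matrix of the braid and $d$ the vector of its diagonal entries. If the 3-manifold is an integral homology sphere, set
\begin{equation}\label{eq:delta}
\delta=\tfrac18\bigl(d^TQ^{-1}d-\sigma(Q)\bigr)\in\Z .
\end{equation}

\begin{theorem}\label{thm:delta}
Two planar open books of an oriented integral homology sphere become isomorphic after positive and negative Hopf stabilizations that keep the pages planar if and only if they have the same $\delta$. On each homology sphere, $\delta$ takes all integer values.
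\end{theorem}

Without planarity there is no obstruction, by the solution of Harer's conjecture \cite{Ha} due to Giroux and Goodman \cite{GG}. Like Harer, we argue by Kirby calculus. Kirby calculus for closed braids that need not be pure was studied in \cite{KS}, and knots on planar pages in \cite{On}.

\subsection{Folded Symplectic Manifolds and Open Books}\label{sec:prelim}

A closed 2-form $\omega$ on a 4-manifold is \emph{folded symplectic} if $\omega^2$ vanishes transversely, along a hypersurface $Z$ called the \emph{fold}, and $\omega|_Z$ has no zeros. The fold is \emph{stable} if some 1-form $\alpha$ on $Z$ satisfies $\alpha\wedge\omega|_Z>0$ and $\ker\omega|_Z\subset\ker d\alpha$. This holds if $\omega|_Z=d\alpha$ for a contact form $\alpha$.

A \emph{page} $P$ is a disk $D$ with finitely many open disks, the \emph{holes}, removed. We write $\Map(P)$ for its mapping class group relative to the boundary. Mapping classes act on the right, and words are read from left to right. A \emph{curve} is a simple closed curve $\gamma\subset P$. It bounds a disk $\Delta_\gamma\subset D$, and $t_\gamma$ is the right-handed Dehn twist about it. A hole and its boundary curve have the same name. If $\Delta_\gamma$ and $\Delta_\eta$ are disjoint and joined by an arc in $P$, then $\gamma+\eta$ is the boundary of a neighborhood of the union.

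Suppose $\Delta_\gamma$, $\Delta_\eta$, $\Delta_\theta$ are disjoint, and $\gamma$ is joined to $\eta$ and $\theta$ by disjoint arcs outside these disks. Let $\kappa$ bound a neighborhood of the union. Following the two arcs and passing on either side of $\gamma$ gives two curves of the form $\eta+\theta$. Named suitably $\zeta$ and $\zeta'$, they satisfy the lantern relation
\begin{equation}\label{eq:lantern}
t_{\gamma+\eta}\,t_\zeta\,t_{\gamma+\theta}
=t_{\gamma+\eta}\,t_{\gamma+\theta}\,t_{\zeta'}
=t_\kappa t_\gamma t_\eta t_\theta .
\end{equation}

A \emph{planar open book} is a pair $(P,\varphi)$ with $\varphi\in\Map(P)$, up to orientation preserving diffeomorphism. Its 3-manifold is $Y(P,\varphi)$. We use three standard facts; see \cite{GS,EF}.
\begin{enumerate}
\item[(A)] $\varphi$ is a framed pure braid in $D\times[0,1]$ with one strand for each hole, and $Y(P,\varphi)$ is surgery on its closure $\hat\varphi\subset S^3$. If $\varphi=\prod t_{\gamma_j}^{\epsilon_j}$, the entry $Q_{xy}$ of the linking matrix is the sum of the $\epsilon_j$ for which $\gamma_j$ encloses both $x$ and $y$.
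\item[(B)] A word $u=\prod t_{\gamma_j}^{\epsilon_j}$ with $\epsilon_j=\pm1$ defines an achiral Lefschetz fibration $X(P,u)$. It is $P\times D^2$ with 2-handles attached along the $\gamma_j$ on successive pages, with framing $-\epsilon_j$ relative to the page. Its boundary is the open book whose monodromy is the product of $u$. It is \emph{positive} if all $\epsilon_j=1$, and \emph{allowable} if all $\gamma_j$ are nonzero in $H_1(P)$.
\item[(C)] If $u$ and $v$ have the same product, then $X(P,u)\cup\overline{X(P,v)}$ is the union of $\partial P\times D^3$ and the achiral Lefschetz fibration over $S^2$ with word $uv^{-1}$. It depends only on this word up to Hurwitz moves, which replace adjacent letters $s,t$ by $t,\,t^{-1}st$.
\end{enumerate}

\begin{definition}
A \emph{planar stabilization} of $(P,\varphi)$ is $(P',\varphi t_\gamma^{\pm1})$, where $P'$ is $P$ with a 1-handle attached to a single boundary component, and $\gamma$ meets the cocore once. We write $\sim$ for the equivalence relation this generates.
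\end{definition}

A hole $x$ is \emph{free} for a collection of diffeomorphisms and curves if some arc from $x$ to $\partial D$, its \emph{slit}, misses their supports. Viewing the slit as a cocore gives the following rule.
\begin{enumerate}
\item[(S)] If $x$ is free for $\varphi_1,\varphi_2$ and $\gamma$ meets the slit once, then $(P,\varphi_1t_\gamma^{\pm1}\varphi_2)$ is a planar stabilization of $(P\cup x,\varphi_1\varphi_2)$.
\end{enumerate}

\begin{lemma}\label{lem:common}
Equivalent planar open books become isomorphic after finitely many planar stabilizations of each.
\end{lemma}

\begin{proof}
Take two planar stabilizations of $(P,\varphi)$, with twists $t_1$ and $t_2$ of either sign. By an isotopy in a collar of $\partial P$, where $\varphi$ is the identity, move both feet of the second handle into an interval that misses the feet of the first. Attaching both handles now gives a planar surface. With monodromy $\varphi t_1t_2$ it is a single planar stabilization of each of the two open books. Applying this repeatedly puts all stabilizations in a chain of moves before all destabilizations.
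\end{proof}

\section{Motivating Example}\label{sec:example}

For $S^4$ take $P=D$ and two empty words, so that $X_\pm=B^4$. Each side completes to $\C^2$ and is foliated by the planes $\{z_2=\mathrm{const}\}$, all asymptotic to one Hopf circle. Each family compactifies to a disk whose boundary points are the pages of the open book of $S^3$, and the two disks form a sphere. The next example is the lantern relation. Its two sides describe the disk cotangent bundle of $\R P^2$ and the disk bundle over $S^2$ of Euler number $-4$. This is the decomposition of $\C P^2$ along the boundary of a neighborhood of a conic.

A general $X$ consists of two 1-handlebodies and a cobordism of 2-handles between them. Suppose the attaching circles lie on a planar page with framings $\pm1$. Then both ends of the cobordism are planar open books of connected sums of copies of $S^1\times S^2$. We need both to be equivalent to open books with trivial monodromy.

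This is not automatic even on $S^3$. Let $P$ have three holes and let
\begin{equation}\label{eq:example}
\varphi=t_x^2\,t_y^{-1}t_z^{-1}\,t_{\partial D},\qquad
Q=\begin{pmatrix}3&1&1\\1&0&1\\1&1&0\end{pmatrix}.
\end{equation}
Then $Y(P,\varphi)$ is surgery on a $(-1)$-framed unknot with meridians framed $2,-1,-1$, which blows down to $S^3$. But $\sigma(Q)=1$ and $d^TQ^{-1}d=9$, so $\delta=1$.

We therefore keep track of a characteristic cohomology class throughout. To each framed link with such a class we assign a planar open book, well defined up to $\sim$ and unchanged by the appropriate Kirby moves. A general link has maxima and minima, which a pure braid lacks. We simulate them by $0$-framed circles around pairs of strands.

\section{Cut Words}\label{sec:cut}

\subsection{Definition of Cut Words}

\begin{definition}
A \emph{cut word} on $P$ is a cyclic word whose letters are elements of $\Map(P)$ and symbols $E_\gamma$, where $\gamma$ is a curve. A \emph{finger} for $\gamma$ is an embedded arc in $P$ from $\partial D$ to $\gamma$ that meets $\Delta_\gamma$ only at its end.

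To \emph{realize} a cut word, choose a finger for each symbol, with distinct initial points. Enlarge $D$ by a collar. For each finger $e$, put a new hole $h$ in the collar beside its initial point, join $h$ to $\gamma$ along $e$, and replace $E_\gamma$ by
\[
G(e)=t_{\gamma+h}\,t_\gamma^{-1}t_h^{-1}.
\]
The result is a planar open book.
\end{definition}

In the braid $G(e)$ only $h$ moves: it runs along $e$, goes once around $\gamma$ and returns. The hole $h$ is free for all other letters, with a radial slit in the collar.

For subwords we write $u\sim v$ if exchanging them in any cut word gives equivalent open books. To prove such a relation we may first realize all other symbols. The rest of the word is then one mapping class $\psi$ of a larger page, which we again call $P$.

\subsection{Relations between Cut Words}

Let $h,h'$ be two new holes in the collar, with radial slits $a,a'$. Write $P^h$ and $P^{h'}$ for the pages with just one of them added.

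\begin{lemma}\label{lem:key}
Let $\psi\in\Map(P)$ and let $\gamma\subset P$ be a curve. Let $\eta$ be a curve that meets $a$ once and misses $a'$, with $\Delta_\eta\cap\Delta_\gamma=\emptyset$. Join $\eta$ to $\gamma$ by an arc missing both slits. Let $e'$ be a finger from $h'$ to $\gamma$ that misses this arc, $\Delta_\eta$ and $a$. Then
\[
(P^h,\psi\,t_{\gamma+\eta}t_\eta^{-1})\sim(P^{h'},\psi\,G(e')^{-1}).
\]
\end{lemma}

\begin{proof}
On the page with both holes, (\ref{eq:lantern}) with $\theta=h'$ gives
\[
\psi\,t_{\gamma+\eta}t_\eta^{-1}\,t_\zeta=\psi\,t_\kappa\,G(e')^{-1}.
\]
On the left only $\zeta$ meets $a'$, and it does so once. On the right only $\kappa$ meets $a$, also once. By (S) this open book is a planar stabilization of both.
\end{proof}

Let $\Pi_\gamma\subset\Map(P)$ consist of the classes supported outside $\Delta_\gamma$ that become trivial when $\Delta_\gamma$ is filled in. We call them \emph{pushes} of $\gamma$. By the Birman exact sequence \cite{FM}, $\Pi_\gamma$ is generated by $t_\gamma$ and the elements
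\[
p=t_{\gamma+\theta}\,t_\gamma^{-1}t_\theta^{-1},\qquad \Delta_\theta\cap\Delta_\gamma=\emptyset .
\]

\begin{proposition}\label{prop:rel}
\begin{enumerate}
\item[(a)] Up to $\sim$, the realization of a cut word does not depend on the fingers.
\item[(b)] $E_\gamma\psi\sim\psi E_{\gamma\psi}$ for $\psi\in\Map(P)$. If $\gamma\cap\theta=\emptyset$ then $E_\gamma E_\theta\sim E_\theta E_\gamma$.
\item[(c)] $gE_\gamma\sim E_\gamma\sim E_\gamma g$ for $g\in\Pi_\gamma$.
\item[(d)] $E_\gamma E_\theta\sim E_\gamma E_{\gamma+\theta}$ if $\Delta_\gamma\cap\Delta_\theta=\emptyset$.
\item[(e)] Suppose a hole $x$ is free for all letters except one symbol $E_\gamma$, and $\gamma$ meets the slit once. Then deleting $E_\gamma$ and filling in $x$ gives an equivalent word.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Lemma \ref{lem:key} with $\eta=h$ shows that
\begin{equation}\label{eq:flip}
G(e)t_\gamma\sim G(e')^{-1}\qquad\text{for disjoint fingers }e,e'.
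\end{equation}
Given disjoint $e,e'$, let $e''$ be a parallel copy of $e'$. Then $G(e)t_\gamma\sim G(e'')^{-1}\sim G(e')t_\gamma$. The rest of the word is arbitrary, so $G(e)\sim G(e')$.

If $e$ and $e'$ cross, follow $e'$ from $\partial D$ to the first crossing and then follow $e$ to $\gamma$. A push-off of this path is a finger that misses $e$ and has fewer crossings with $e'$ than $e$ has. Induction finishes the proof.

(b) The first relation is the identity $G(e)\psi=\psi G(e\psi)$. For the second, we may assume that $\gamma$ does not lie in $\Delta_\theta$. Realize $E_\gamma$ by a finger $e$ that misses $\theta$. Then $G(e)$ fixes $\theta$, and the first relation applies.

(c) Pushes of $\gamma$ fix $\gamma$, so by (b) it suffices to show $gE_\gamma\sim E_\gamma$ for the generators. For $p$, choose a finger $e$ that misses $\Delta_\theta$ and the arc from $\gamma$ to $\theta$. The second form of (\ref{eq:lantern}), applied to $\gamma,\theta,h$, gives
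\[
p\,G(e)\,t_\gamma=t_\kappa t_{\zeta'}^{-1}.
\]
Here $\zeta'$ encloses $\theta$ and $h$ and meets the slit $a$ once, and $\kappa=\gamma+\zeta'$ along an arc missing $a$. The union of $a$, $\Delta_{\zeta'}$, this arc and $\Delta_\gamma$ does not separate $D$, so there is a finger $e'$ as in Lemma \ref{lem:key} with $\eta=\zeta'$. Hence $pG(e)t_\gamma\sim G(e')^{-1}$. By (\ref{eq:flip}) and (a) this is equivalent to $G(e)t_\gamma$, so $pE_\gamma\sim E_\gamma$.

For $t_\gamma$, add a free hole $k$ in the collar. Using (S), the case just proved with $\theta=k$, and (S) again,
\[
\psi E_\gamma\ \sim\ \psi t_kE_\gamma\ \sim\ \psi\,t_{\gamma+k}t_\gamma^{-1}E_\gamma\ \sim\ \psi\,t_\gamma^{-1}E_\gamma .
\]

(d) Choose a finger for $\theta$ that misses $\Delta_\gamma$ and the joining arc, and use it for $\gamma+\theta$ as well. The realizations of $E_\theta$ and $E_{\gamma+\theta}$ are supported outside $\Delta_\gamma$ and agree when $\Delta_\gamma$ is filled in. They differ by a push of $\gamma$, so (c) applies.

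(e) Choose all fingers to miss the slit. By (c) we may replace $E_\gamma$ by $G(e)t_\gamma=t_{\gamma+h}t_h^{-1}$. Rule (S) removes $x$ together with $t_{\gamma+h}$, and then $h$ together with $t_h^{-1}$.
\end{proof}

\section{The Open Book of a Decorated Link}\label{sec:links}

\subsection{Decorated Links}

For an oriented framed link $L\subset S^3$, let $W_L$ be $B^4$ with 2-handles attached along $L$, and let $Y(L)=\partial W_L$. The components form a basis of $H_2(W_L)$, and the framing of $K$ is $f(K)=K\cdot K$. For $v\in H_2(W_L)$ let $v^\flat$ be the homomorphism $u\mapsto v\cdot u$.

\begin{definition}
A \emph{decoration} of $L$ is a homomorphism $c:H_2(W_L)\to\Z$ with $c(K)\equiv f(K)\pmod 2$ for all components $K$. An unknotted component $K$ with $f(K)=\pm1$ may be \emph{blown down} provided that $c(K)=\pm1$. Each other component $K'$ is twisted as usual and is decorated by the value of $c$ on $K'-f(K)(K'\cdot K)K$. We write $\approx$ for the equivalence relation generated by isotopy and these blow-downs.
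\end{definition}

Decorations are the Chern vectors of spin$^c$ Kirby calculus \cite{DM}. The restriction $c(K)=\pm1$ is essential here. The next lemma adapts an argument of Fenn and Rourke \cite{FR}.

\begin{lemma}\label{lem:slide}
Handle slides and orientation reversals, with $c$ kept fixed as a homomorphism, preserve the $\approx$-class.
\end{lemma}

\begin{proof}
Suppose $L'$ arises from $L$ by sliding a component over $K$. Blow-ups at self-crossings make $K$ an unknot. A blow-up along a meridian changes $(f(K),c(K))$ by $(\pm1,\pm1)$, with any choice of signs, so we can also reach $f(K)=c(K)=1$. Perform these blow-ups away from the band, in both $L$ and $L'$. The resulting links still differ by a slide over $K$. After blowing down $K$ they are isotopic. Their decorations agree, because adding $\pm K$ to a class does not change its projection to $K^\perp$.

The same blow-ups and blow-down give equal results for the two orientations of $K$.
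\end{proof}

The idea of the following proof goes back to Wall \cite{Wa}.

\begin{lemma}\label{lem:shift}
If $v\in H_2(W_L)$ satisfies $c(v)=v\cdot v$, then $(L,c)\approx(L,c-2v^\flat)$.
\end{lemma}

\begin{proof}
If $v\cdot v$ is odd, add a split unknot $U$ with $f(U)=c(U)=1$ and replace $v$ by $v+U$. The new decoration takes the value $-1$ on $U$, so $U$ can be blown down afterwards. Hence we may assume $v\cdot v=2m$.

Add split unknots $A$ and $A'$ with $f(A)=c(A)=1$ and $f(A')=c(A')=-1$. A slide and a reversal replace $A'$ by $B=A-A'$. This is a $0$-framed meridian of $A$, with $c(B)=2$.

Slide $A$ over components of $L$, keeping $B$ as its meridian, until its class is $A+v$. Slides over $B$ change any crossing of $A$ with $L$ or with itself, and change the framing of $A$ by any even number. They do not change the framed link $L$. So we can make $A$ an unknot with framing $1$, split from $L$, once more.

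The link is now isotopic to the original $L\cup A\cup B$. The linking numbers show that the new class of $A$ is $A+v-mB$, and that of a component $K$ of $L$ is $K-(v\cdot K)B$. Their decorations are $1$ and $c(K)-2v\cdot K$. We can therefore remove $A\cup B$ in the way it was introduced.
\end{proof}

\begin{proposition}\label{prop:kirby}
Suppose $Y(L)$ and $Y(L')$ are orientation preservingly diffeomorphic and have torsion free first homology. Let $c=v^\flat$ and $c'=v'^\flat$ be decorations with
\[
v\cdot v-\sigma(W_L)=v'\cdot v'-\sigma(W_{L'}).
\]
Then $(L,c)\approx(L',c')$.
\end{proposition}

\begin{proof}
By Kirby's theorem \cite{Ki}, the links are related by handle slides after split $\pm1$-framed unknots are added to each. Decorate these unknots by $1$, which preserves the hypotheses. By Lemma \ref{lem:slide} we may then assume $L=L'$.

The class $(c-c')/2$ is integral and twice it lies in the image of $\flat$. The cokernel of $\flat$ is $H_1(Y(L))$, so $(c-c')/2=u^\flat$ for some $u$. Then $v'$ and $v-2u$ differ by an element of the kernel of $\flat$, and $v'\cdot v'=v\cdot v$ becomes $c(u)=u\cdot u$. Apply Lemma \ref{lem:shift}.
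\end{proof}

\subsection{Plats}

When we speak of arcs between holes, we treat the holes as points.

A \emph{frame} $T$ is a family of disjoint, non-nested circles in $D$, called \emph{polygons}. Every hole lies on a polygon, and every polygon contains a positive even number of holes. The sides of each polygon are labeled alternately \emph{upper} and \emph{lower}, and $T^+$, $T^-$ denote the two families of sides. Orient the polygons counterclockwise. Put $s_x=1$ if an upper side starts at the hole $x$, and $s_x=-1$ otherwise. The \emph{curve of a side} is the boundary of its neighborhood.

A \emph{plat} is a pair $(T,\beta)$ with $\beta\in\Map(P)$. Its link $L(T,\beta)$ consists of the pure braid $\beta\subset D\times[0,1]$, the arcs $T^-\times\{0\}$ and the arcs $T^+\times\{1\}$. It has one oriented component $K$ for each polygon. For a curve $\gamma$, let $\ell_K(\gamma)$ be the sum of $s_x$ over the holes of $K$ inside $\gamma$. This is the linking number of $K$ with a horizontal counterclockwise copy of $\gamma$. If $\beta=\prod t_{\gamma_j}^{\epsilon_j}$, we frame and decorate the link by
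\begin{equation}\label{eq:fc}
f(K)=\sum_j\epsilon_j\,\ell_K(\gamma_j)^2=\sum_{x,y\in K}s_xs_yQ_{xy},\qquad
c(K)=\sum_j\epsilon_j\,\ell_K(\gamma_j)=\sum_{x\in K}s_xQ_{xx}.
\end{equation}
A twist $t_x$ about a hole of $K$ changes $(f(K),c(K))$ by $(1,s_x)$, so all framings and decorations occur. The curve of a side has $\ell_K=0$ for all $K$, so its pushes contribute nothing to (\ref{eq:fc}).

\begin{definition}
Omit one side of each polygon. Let $E^\pm$ be the product of the symbols $E_\gamma$ over the curves of the remaining sides in $T^\pm$. The cut word of the plat is
\[
w(T,\beta)=\beta\,E^+E^- .
\]
\end{definition}

By Proposition \ref{prop:rel}(b), the order within $E^+$ or $E^-$ is irrelevant, and symbols of different polygons commute.

\begin{lemma}\label{lem:manifold}
Omit upper sides. The 3-manifold of a realization of $w(T,\beta)$ is $Y(L(T,\beta))$. Curves in $P$ on the page just after $\beta$, with the page framing, correspond to the same curves placed horizontally just below $T^+\times\{1\}$, with framing $0$.
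\end{lemma}

\begin{proof}
Use the surgery description (A). The hole $h$ of a symbol $E_\gamma$ gives a $0$-framed strand that stays in the collar except while it visits $\gamma$. Pull its stationary part across the braid axis, along the slit, and retract the finger. It becomes a horizontal copy $C$ of $\gamma$, whose disk meets two strands.

Suppose these strands belong to different components. Slide one over the other so that it leaves the disk, and cancel the other against its meridian $C$. This replaces the two strands by a cap below and a cup above the level of $C$, both along the given side. It does not affect the additional horizontal curves. The sides that are not omitted form a forest, so we can do this for all symbols in turn. The component of a polygon $K$ then has class $\pm\sum_{x\in K}s_x[x]$, hence framing (\ref{eq:fc}).

It remains to look at the part of the link between the cups of $E^+$ and the caps of $E^-$. For each polygon this is one arc, which joins the strands at the ends of the omitted side and follows the other sides. These arcs are unknotted and lie in disjoint balls, so each is isotopic to a cap along the omitted side.
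\end{proof}

\begin{lemma}\label{lem:absorb}
The class of $w(T,\beta)$ does not depend on the omitted sides. It is unchanged if $\beta$ is replaced by $g^-\beta g^+\tau$. Here $g^\pm$ is a product of pushes of curves of sides in $T^\pm$, and $\tau$ is a product of twists about holes that contributes nothing to (\ref{eq:fc}).
\end{lemma}

\begin{proof}
Fix a polygon, with upper curves $\gamma_i$ and lower curves $\theta_i$, and let $\kappa$ be the curve surrounding it. Any $\gamma_j$ is turned into $\kappa$ by summing it with the other $\gamma_i$, and likewise for any $\theta_l$. By Proposition \ref{prop:rel}(b) and (d), for all $j$ and $l$,
\[
\prod_{i\ne j}E_{\gamma_i}\prod_iE_{\theta_i}\ \sim\
\prod_{i\ne j}E_{\gamma_i}\cdot E_\kappa\cdot\prod_{i\ne l}E_{\theta_i}\ \sim\
\prod_iE_{\gamma_i}\prod_{i\ne l}E_{\theta_i}.
\]
This proves the first claim.

If only lower sides are omitted, $E^+$ absorbs the factors of $g^+$ one at a time, by Proposition \ref{prop:rel}(c). If only upper sides are omitted, $E^-$ absorbs $g^-$, since the word is cyclic.

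The exponents in $\tau$ sum to zero over the holes of each sign on each polygon. So $\tau$ is a product of terms $t_xt_z^{-1}$, where $x,y,z$ are consecutive holes on a polygon with at least four sides. Twists about holes commute with all letters. Let $\gamma$ and $\theta$ be the curves of the sides $xy$ and $yz$, say upper and lower, and omit a third side. Let $\eta$ surround the path $xyz$. Then $t_\eta t_z^{-1}\in\Pi_\gamma$ and $t_\eta t_x^{-1}\in\Pi_\theta$. Hence
\[
E_\gamma t_zE_\theta\sim E_\gamma t_\eta E_\theta\sim E_\gamma t_xE_\theta .\qedhere
\]
\end{proof}

\subsection{Invariance under Isotopy}

A \emph{bridge diagram} consists of finitely many points in $D$ and two families $A^-,A^+$ of arcs. Each family is a set of disjoint embedded arcs joining the points in pairs. The diagram describes the link in which $A^+$ passes over $A^-$, and we orient this link.

The plat $(T,\beta)$ has the bridge diagram $(T^-,T^+\beta^{-1})$. Every bridge diagram arises in this way. Indeed, any two labeled families of disjoint oriented arcs in $D$ differ by a diffeomorphism. So there is a frame with $T^-=A^-$ in which $T^+$ pairs the points as $A^+$ does, and there is a pure braid taking $A^+$ to $T^+$.

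We need a form of Birman's theorem on plats \cite{Bi}.

\begin{lemma}\label{lem:bridge}
Bridge diagrams of isotopic oriented links with labeled components are related by the following moves:
\begin{enumerate}
\item[(i)] isotopy of $D$, or isotopy of one family relative to the points;
\item[(ii)] moving an arc across another arc of the same family;
\item[(iii)] inserting a short arc of one family into an arc of the other family next to an endpoint, or the inverse.
\end{enumerate}
\end{lemma}

\begin{proof}
By (i) and (ii) an inserted short arc can be moved along the arc that contains it, so we may insert anywhere. Any two divisions of a link diagram into overpasses and underpasses then have a common refinement. For a suitable division, the first and second Reidemeister moves are of type (i). For the third, let the middle strand cross the bottom strand in a short overpass. The top strand moves across this overpass, which is a move of type (ii).
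\end{proof}

\begin{proposition}\label{prop:isotopy}
The class of $w(T,\beta)$ depends only on the isotopy class of the decorated link $L(T,\beta)$.
\end{proposition}

\begin{proof}
We treat the three moves, keeping the framing and decoration fixed.

(i) Let $(T,\beta)$ and $(T',\beta')$ have the same diagram up to move (i). After applying a diffeomorphism, $T'^-=T^-$ and $T'^+\beta'^{-1}=T^+\beta^{-1}$ up to isotopy. The two frames have the same cyclic orders and are both counterclockwise, so some $g\in\Map(P)$ carries $T$ to $T'$. Conjugation by $g$ identifies $w(T',\beta')$ with $w(T,g\beta'g^{-1})$. We have $g\beta'g^{-1}=g\beta g'$, where $g$ preserves each arc of $T^-$ and $g'=\beta^{-1}\beta'g^{-1}$ preserves each arc of $T^+$.

A mapping class that preserves each arc of $T^+$ preserves their curves. Inside each curve lies a pair of pants, on which it acts by boundary twists. Outside the curves it is a framed pure braid of the disks they bound, hence a product of their pushes. The same holds for $T^-$. So $g\beta g'=g^-\beta g^+\tau$, with $\tau$ a product of twists about holes. The framings and decorations agree, so $\tau$ contributes nothing to (\ref{eq:fc}). Lemma \ref{lem:absorb} applies.

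(ii) Suppose an arc is moved across an arc with curve $\gamma$. The old and new families are isotopic once the latter arc and its endpoints are erased. Extend this isotopy to $D$, and then bring $\Delta_\gamma$ back to its place in the complement of the other arcs. This shows that the families differ by a push of $\gamma$. The new diagram therefore comes from $(T,g^-\beta)$ or $(T,\beta g^+)$, and Lemma \ref{lem:absorb} applies again.

(iii) Replace a hole $x$ by a disk containing three holes $x_1,x_2,x_3$ in a row, and extend $\beta$ over this disk by the identity. The lower side at $x$ is now attached to $x_1$ and the upper side to $x_3$. There is a new upper side $x_1x_2$, with curve $\theta$, and a new lower side $x_2x_3$, with curve $\gamma$. This realizes the move and preserves (\ref{eq:fc}).

Omit only old sides. The curve of the lower side at $x_1$, summed with $\gamma$, is the original curve of that side. The same is true of the upper side at $x_3$ and $\theta$. By Proposition \ref{prop:rel}(b) and (d), the new word is equivalent to the old word with $E_\theta E_\gamma$ inserted. Realize the old word as a mapping class $\psi$ supported outside the disk $x$. We must remove the two symbols from the cyclic word $\psi E_\theta E_\gamma$.

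Choose a slit $a$ for $x_3$ that misses $\Delta_\theta$ and meets $\gamma$ once. There is a class $\psi_0$ supported away from $\Delta_\gamma\cup a$ that agrees with $\psi$ when $\Delta_\gamma$ is filled in. By Proposition \ref{prop:rel}(c) we may replace $\psi$ by $\psi_0$. Proposition \ref{prop:rel}(e) now removes $x_3$ and $E_\gamma$. Prolong $a$ along the side $x_2x_3$ to a slit for $x_2$. It meets $\theta$ once and misses the support of $\psi_0$, so we can also remove $x_2$ and $E_\theta$. What remains is the old open book.
\end{proof}

We denote this class of planar open books by $\OB(L,c)$.

\subsection{Invariance under Blow-Downs}

\begin{lemma}\label{lem:position}
Let $(L\cup K_1\cup\dots\cup K_r,c)$ be a decorated link in which the $K_i$ form an unlink, with $f(K_i)=-\epsilon_i=\pm1$ and $c(K_i)=\pm1$. After an isotopy, the decorated sublink $L$ is $L(T,\beta)$ for some plat, and the $K_i$ are disjoint horizontal curves $\gamma_i$ just below $T^+\times\{1\}$. Moreover, blowing down all $K_i$ gives the decorated link $L(T,\beta\prod t_{\gamma_i}^{\epsilon_i})$.
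\end{lemma}

\begin{proof}
Orient $K_i$ so that $c(K_i)=1$. Isotope disjoint spanning disks into one horizontal level, so that each $K_i$ runs counterclockwise and $L$ crosses the disks vertically. Pull the maxima of $L$ up and the minima down, avoiding the disks. A level preserving isotopy then moves the top and bottom arcs to the sides of a frame and makes the strands vertical above the disks. Twists about holes adjust the framing and decoration of $L$.

Blowing down $K_i$ inserts the full twist $t_{\gamma_i}^{\epsilon_i}$. It replaces a class $K$ by $K+\epsilon_i\ell_K(\gamma_i)K_i$. So it adds $\epsilon_i\ell_K(\gamma_i)^2$ to $f(K)$ and $\epsilon_i\ell_K(\gamma_i)$ to $c(K)$, in agreement with (\ref{eq:fc}).
\end{proof}

\begin{theorem}\label{thm:OB}
If $(L,c)\approx(L',c')$, then $\OB(L,c)=\OB(L',c')$. Every planar open book $(P,\varphi)$ lies in $\OB(\hat\varphi,d)$, where $d$ assigns to each strand its framing.
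\end{theorem}

\begin{proof}
Put $L\cup K$ in the position of Lemma \ref{lem:position} with $r=1$. Add a polygon with two holes $x,y$ in a collar of $D$, join $x$ to $\gamma$ by a finger, and set
\[
\beta'=\beta\,t_\gamma^{\epsilon}\,t_{\gamma+x}^{-\epsilon}.
\]
In the last two factors only $x$ moves, and it goes once around $\gamma$. So the link of the new plat is $L\cup K$. The two ways of labeling the new sides give the two orientations of $K$, and the counterclockwise one has $s_x=-\epsilon$. By (\ref{eq:fc}) it has $f(K)=-\epsilon$ and $c(K)=1$, while $f$ and $c$ are unchanged on $L$. Thus the new plat represents $(L\cup K,c)$.

Proposition \ref{prop:rel}(e) removes $y$ and the single symbol of the new polygon. Rule (S) then removes $x$ and $t_{\gamma+x}^{-\epsilon}$. This leaves $w(T,\beta t_\gamma^\epsilon)$, the word of the blown-down link.

For the second claim, join each hole $x$ of $P$ to a new hole $x'$ in a collar, by disjoint arcs. Double these arcs to two-sided polygons with $s_x=1$. The plat with braid $\varphi$ represents $(\hat\varphi,d)$. Proposition \ref{prop:rel}(e) removes each $x'$ together with its symbol and leaves $(P,\varphi)$.
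\end{proof}

In particular, if $U$ is a $0$-framed unlink, then $\OB(U,0)$ contains an open book with trivial monodromy.

\section{Existence of Planar Folds}\label{sec:existence}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take a handle decomposition of $X$ with one 0-handle and one 4-handle. Let $U$ be the unlink of dotted circles, given the framing $0$, and let $K$ be the attaching link of the 2-handles. The 2-handles form a cobordism $V$ from $Y(U)$ to $Y(U\cup K)$. Both ends are connected sums of copies of $S^1\times S^2$. Every diffeomorphism of such a sum extends over the 1-handlebody it bounds \cite{LP}. Hence closing both ends of $V$ with 1-handlebodies, in any way, gives $X$.

\smallskip
\emph{Step 1: the decoration.} The intersection form of $X$ has a characteristic element of square $\sigma(X)$. Indeed, by Donaldson's theorem \cite{Do} and the classification of indefinite forms, it is either diagonal, or even with a hyperbolic summand. In the first case take the sum of a diagonal basis. In the second take $2a+\frac{\sigma(X)}4b$ for a hyperbolic pair $a,b$, noting that $8$ divides $\sigma(X)$. So $X$ has a spin$^c$ structure with $c_1^2=\sigma(X)$.

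Let $X'$ be the union of $W_{U\cup K}$ with the 3- and 4-handles. It arises from $X$ by surgery on circles, and the belt spheres represent the components of $U$. The spin$^c$ structure extends over the trace of the surgery, which has only 2-handles. The belt spheres bound in the trace, and $c_1^2$ and $\sigma$ are bordism invariants. So on $X'$ we have $c_1^2=\sigma(X')$, and $c_1$ vanishes on the components of $U$.

Let $c$ be the restriction of $c_1$ to $W_{U\cup K}$. Since $H_2(W_{U\cup K})\to H_2(X')$ is onto, $c=v^\flat$ with $v\cdot v=\sigma(W_{U\cup K})$. Proposition \ref{prop:kirby} gives
\begin{equation}\label{eq:top}
(U\cup K,c)\approx(U',0)
\end{equation}
for a $0$-framed unlink $U'$.

\smallskip
\emph{Step 2: a planar page containing the attaching link.} Blow up at crossings of $K$ with itself and along meridians of $K$, using at least one meridian of each component. As in Lemma \ref{lem:slide} we obtain $(U\cup C\cup K',c)$, where $C$ consists of the new circles and $K'$ is an unlink with $f=\pm1$ and $c=\pm1$ on each component. The cobordism $V$ is obtained by attaching 2-handles to $Y(U\cup C)$ along $K'$. The sublink $U\cup C$ is an unlink, so
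\begin{equation}\label{eq:bottom}
(U\cup C,c)\approx(U,0).
\end{equation}

Apply Lemma \ref{lem:position} with $L=U\cup C$. It gives a plat $(T,\beta)$ and curves $\gamma_i$. Each $\gamma_i$ encloses a hole, because it links a component of $C$. Let $(P,\varphi)$ be a realization of $E^+E^-\beta$, and put $\tau=\prod t_{\gamma_i}^{\epsilon_i}$. By Lemma \ref{lem:manifold}, $V$ is the cobordism from $Y(P,\varphi)$ to $Y(P,\varphi\tau)$ formed by the Lefschetz handles of the word $\tau$.

The open book $(P,\varphi)$ lies in $\OB(U\cup C,c)$. The open book $(P,\varphi\tau)$ realizes $w(T,\beta\tau)$, so it lies in $\OB(U\cup K,c)$ by Lemma \ref{lem:position} and Theorem \ref{thm:OB}. By (\ref{eq:top}), (\ref{eq:bottom}) and Theorem \ref{thm:OB}, both are equivalent to open books with trivial monodromy.

\smallskip
\emph{Step 3: filling the ends.} Call an open book \emph{standard} if it arises from some $(P_0,\mathrm{id})$ by planar stabilizations. Each stabilization adds a cancelling pair of handles to $P_0\times D^2$. So the monodromy of a standard open book has an allowable word whose total space is a 1-handlebody.

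Up to conjugation, a planar stabilization of either $(P,\varphi)$ or $(P,\varphi\tau)$ is obtained by enlarging $P$ and replacing $\varphi$ by $t\varphi$, where $t$ is the new twist. This stabilizes both open books. It takes place near an arc on a page other than that of the $\gamma_i$, so it does not change $V$. By Lemma \ref{lem:common} we can make first $(P,\varphi)$ and then $(P,\varphi\tau)$ standard in this way, and the first remains standard. The $\gamma_i$ remain nonzero in $H_1(P)$.

Let $u$ and $u'$ be the resulting words for $\varphi$ and $\varphi\tau$. Then
\[
X\cong X(P,u)\cup V\cup\overline{X(P,u')}=X(P,u\tau)\cup\overline{X(P,u')}.
\]

\smallskip
\emph{Step 4: separating the signs.} Hurwitz moves bring all positive letters of $u\tau u'^{-1}$ to the left. They preserve allowability. The word becomes $u_+u_-^{-1}$, where $u_+$ and $u_-$ are positive and have the same product. By (C), the theorem holds with $X_\pm=X(P,u_\pm)$.
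\end{proof}

\begin{remark}
Surgery on the binding circles replaces $\partial P\times D^3$ by copies of $D^2\times S^2$ and caps the fibers off to spheres. So every closed connected oriented 4-manifold arises from an achiral Lefschetz fibration of genus zero over $S^2$ by surgery on disjoint sections of square zero. In \cite{EF} one section suffices, but the genus is not controlled.
\end{remark}

\section{The Moduli Space of Rational Curves}\label{sec:moduli}

The analysis we need is due to Wendl. Part (1) below is from \cite{We1}, and part (2) is from \cite{We2}.

\begin{theorem}[Wendl]\label{thm:wendl}
Let $(Z,\xi)$ be a contact 3-manifold supported by a planar open book.
\begin{enumerate}
\item[(1)] After an isotopy of the open book, there are a contact form $\alpha$ for $\xi$ and an $\R$-invariant almost complex structure $J_0$ on $\R\times Z$, adapted to $\alpha$, with the following property. The binding $B$ consists of nondegenerate Reeb orbits, and the pages are projections of embedded $J_0$-holomorphic curves of index $2$, positively asymptotic to $B$.
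\item[(2)] Let $\widehat W$ be the completion of a strong symplectic filling with contact form $\alpha$ on the boundary. Let $J$ be a generic compatible almost complex structure equal to $J_0$ on the end. Then the component of the moduli space of $J$-curves containing the pages consists of embedded, Fredholm regular curves. Its compactification is a closed disk. The added points are finitely many interior nodal curves, each with two embedded components and one node, and a boundary circle formed by the pages modulo translation. Every point of $\widehat W$ lies on exactly one curve of the open disk.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Corollary \ref{cor:curves}]
The positive allowable Lefschetz fibrations $X_\pm$ are Stein fillings of the contact structure supported by their common open book \cite{LoP,AO,Pl}. Choose $\alpha$ and $J_0$ as in Theorem \ref{thm:wendl}. After scaling the Liouville forms and attaching collars from the symplectization, both sides have symplectic form $d(\rho\alpha)$ on a collar $\{1-\varepsilon<\rho\le1\}$ of the boundary.

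We glue as in \cite{Ba}, using a coordinate $r$ across $Z$ with $\rho=1-r^2$. The resulting smooth form $\omega$ satisfies
\[
\omega^2=-4r(1-r^2)\,dr\wedge\alpha\wedge d\alpha\quad\text{near }Z,\qquad \omega|_Z=d\alpha .
\]
So it is folded symplectic, with stable fold $Z$.

Identify the two components of $X\setminus Z$ with the completions $\widehat X_\pm$ by stretching the collars. For generic $J_\pm$ equal to $J_0$ on the ends, Theorem \ref{thm:wendl} gives two closed disks $\overline\M_\pm$ of genus zero curves. Their boundaries are the same circle of pages in $Z$, so
\[
\overline\M=\overline\M_+\cup\overline\M_-\cong S^2 .
\]
Each point of $X\setminus Z$ lies on exactly one curve in one of the open disks, and each point of $Z\setminus B$ lies on exactly one page.
\end{proof}

\section{Planar Open Books of Homology Spheres}\label{sec:spheres}

\begin{proof}[Proof of Theorem \ref{thm:delta}]
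The form $Q$ is unimodular and $d$ is characteristic, so (\ref{eq:delta}) is an integer.

We first check that it does not depend on which boundary component is $\partial D$. Label the components $0,\dots,n$, with $0$ the outer one, and write $\varphi=\prod t_{\gamma_j}^{\epsilon_j}$ with $\epsilon_j=\pm1$. Take a rational vector space with an orthogonal basis $e_j$, where $e_j\cdot e_j=\epsilon_j$. Let $k=\sum e_j$, and let $v_i$ be the sum of those $e_j$ for which $\gamma_j$ separates $i$ from $0$. By (A), $Q$ is the Gram matrix of $v_1,\dots,v_n$, and $k\cdot v_i=v_i\cdot v_i$. Hence
\[
8\delta=k_N\cdot k_N-\sigma(N),
\]
where $N$ is the span of the $v_i$ and $k_N$ is the orthogonal projection of $k$ to $N$.

Let $R$ be the isometry that changes the sign of each $e_j$ occurring in $v_1$. If $1$ is taken as the outer component, the $v_i$ are replaced by the vectors $R(v_i-v_1)$, which span $RN$. Also $Rk=k-2v_1$. Since $(k_N-2v_1)\cdot(k_N-2v_1)=k_N\cdot k_N$, the value of $\delta$ is the same.

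We may therefore assume that a given planar stabilization takes place at the outer boundary. By (A) it changes $(Q,d)$, after a change of basis, by adding a summand of rank one with $Q=\pm1$ and $d=\pm1$. So $\delta$ is invariant.

Conversely, $d=v^\flat$ for $v=Q^{-1}d$, and $8\delta=v\cdot v-\sigma(Q)$. If two planar open books of the same oriented homology sphere have equal $\delta$, Proposition \ref{prop:kirby} shows that their decorated braid closures are equivalent. By Theorem \ref{thm:OB} and Lemma \ref{lem:common} they have a common planar stabilization.

Finally, every closed oriented 3-manifold has a planar open book (see \cite{Et}), and $\delta$ is additive under boundary connected sum of pages. The open book (\ref{eq:example}) of $S^3$ has $\delta=1$, and inverting its monodromy gives $\delta=-1$. Hence all integers occur.
\end{proof}

In particular, a fibered link of genus zero in $S^3$ can be obtained from the unknot by plumbing and deplumbing Hopf bands, through fiber surfaces of genus zero, exactly when $\delta=0$.

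\end{document}
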